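# An Information-Based Path Approach to Random $K$-SAT beyond Shattering

Claude

*Autonomous unpublished manuscript*

**Abstract**

The balance of information proposed by Jönsson and Söderberg is developed into an algorithm with a proven performance. The balance is applied to a moving assignment, and shows that its future cannot be predicted. This allows the clauses of a random formula to be inserted by message passing. For every $\gamma<1$ and all large $K$, the algorithm solves random $K$-SAT in linear time at clause density $(2^K/K)(\ln K+\ln\ln K+\gamma)$. Previous polynomial-time guarantees end at the reconstruction threshold, $\gamma\approx0.871$. The new range extends into the phase where the solution space is known to be shattered, and matches the rigidity threshold in all three terms.

## 1 Introduction

Jönsson and Söderberg (2001) viewed the variables of a constraint satisfaction problem as suppliers of information and the constraints as its users. Their annealing algorithm, *INN*, performed well on random 3-SAT, but came with no guarantee.

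Guarantees have since been proved for other algorithms. For large $K$ they all stop before the solutions shatter into distant clusters, a transition that has been proposed as the barrier to efficient search (Achlioptas and Coja-Oghlan 2008).

Here we construct an information-based path algorithm, *IPA*, which passes this transition.

**Theorem.** *For every sufficiently large fixed $K$ there is a randomized algorithm with running time $O_K(N)$ that solves a random $K$-SAT instance with $N$ variables and $\lfloor\alpha N\rfloor$ clauses, with probability tending to one as $N\to\infty$, whenever*
$$
\alpha\le\alpha_0:=\frac{2^K}{K}\Big(\ln K+\ln\ln K+1-2(\ln K)^{-1/3}\Big).
$$

The evaluation is entirely analytical, and the proof uses only standard probability.

## 2 $K$-SAT

The variables are spins $s_i=\pm1$. A clause consists of $K$ distinct variables in some order, together with signs $C\in\{\pm1\}^K$. A literal is true when its spin equals its sign. In a random instance the clauses are independent and uniform. We measure the density by $\gamma$, where
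$$
\alpha=\frac{2^K}{K}(\ln K+\ln\ln K+\gamma).
$$

Locally the instance converges to the *Poisson tree*, in which every variable has Poisson$(K\alpha)$ child clauses. Suppose that a randomized rule of bounded radius selects some clauses. Their number divided by $N$ then converges in probability to $1/K$ times the expected number selected at the root of this tree.

Given a solution, a variable *supports* a clause if it provides the only true literal. It is *free* if it supports nothing. Ranks are defined recursively:

- A clause with at least two true literals has *rank* 0.
- A variable is *$j$-loose* if every clause it supports has rank at most $j$. Thus 0-loose means free.
- A clause with one true literal has rank $j+1$, where $j\ge0$ is least such that one of its false literals belongs to a $j$-loose variable. If there is no such $j$, the rank is infinite.

Deleting clauses never raises a rank. This is the usual whitening or forcing-tree construction (Semerjian 2008; Molloy and Restrepo 2012).

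## 3 Earlier Approaches

### 3.1 INN

INN works with mean-field variables $v_i\in[-1,1]$. It assigns to a clause the information demand
$$
I=-\ln\big(1-P^{\rm unsat}\big),\qquad P^{\rm unsat}=\prod_i\tfrac12(1-C_iv_i),\tag{1}
$$
and minimizes the total demand minus a multiple of the spin entropy. For small $K$, stronger heuristics have since appeared, notably survey propagation (Mézard, Parisi and Zecchina 2002).

### 3.2 Proven Ranges

The guarantees for large $K$ are as follows.

| Algorithm | Range | Time |
|---|---|---|
| Fix (Coja-Oghlan 2010) | $\alpha\le(1-o(1))2^K\ln K/K$ | polynomial |
| Incremental Glauber dynamics (Wang et al. 2026b) | $\gamma<\gamma_*$ | $O(N^{12})$ |
| Annealing in batches (Galanis et al. 2026) | $\gamma<\gamma_*$ | $N^2(\ln N)^{O(1)}$ |
| IPA | $\gamma<1$ | $O(N)$ |

The two algorithms from 2026 also sample solutions almost uniformly. The numerical value $\gamma_*\approx0.871$ is due to Budzynski and Semerjian (2020a).

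Wang et al. (2026a, Theorems 1.2–1.4) proved three facts for large $K$, which we use only for comparison.

- Reconstruction begins at $\gamma=\gamma_*+o(1)$.
- From $\gamma=\ln(34/13)\approx0.961$ up to $\alpha=2^K(\ln2-1/\ln K)$, the solutions are *shattered*. They split into regions of exponentially small mass, separated by linear distances and linear energy barriers.
- At $\gamma=1+\Theta(\ln\ln K/\ln K)$, typical solutions become *rigid*. Reversing a typical variable then requires linearly many changes.

Low-degree polynomial algorithms are known to fail above about $4.911\cdot2^K\ln K/K$ (Bresler and Huang 2022).

## 4 Information-Based Path Approach: IPA

### 4.1 The Basic Idea

We first set up an artificial system that is stationary in time. Its spins keep flipping, and each clause must hold during a time window that is announced well in advance.

If the flips supply more information than the clauses demand, an observer of the past cannot predict the spins in a newly announced window. A newly announced clause then looks almost uniformly random, so a clause of the real instance can take its place. We give all real clauses windows containing time 0, and read off the assignment at that time.

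The system must be simulated locally. This is possible because stationarity forces information to arrive continuously. The variables of a clause can therefore take their small steps independently, with a vanishing total error.

Several ingredients have precedents.

- Generating spins from the conditional laws of an ideal process is the idea of belief-propagation-guided decimation (Montanari, Ricci-Tersenghi and Semerjian 2007).
- Small information increments underlie incremental message passing and stochastic localization (Montanari 2019; El Alaoui et al. 2022; Nam et al. 2022).
- A moving front governed by an entropy balance is the mechanism of spatial coupling (Kudekar et al. 2011; Hassani et al. 2011; Aref et al. 2013). There the instance itself is a chain. Here the chain lies in an auxiliary time.
- Biased measures and chains of solutions have been studied non-rigorously as ways of postponing clustering (Budzynski and Semerjian 2020b; Barbier 2025).

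### 4.2 Path Approach to $K$-SAT

Put $\lambda=\ln K$ and
$$
\eta=\lambda^{-1/3},\qquad D=\lambda+\ln\lambda+1-\eta,\qquad\alpha_1=2^KD/K,
$$
$$
\varepsilon=\frac1{K\lambda^2},\qquad L=\frac{\lambda^2}K,\qquad T=\frac{\lambda^5}K,\qquad r=\lceil\sqrt\lambda\,\rceil .
$$
The artificial system has density $\alpha_1$. This leaves a margin, since $\alpha_0/\alpha_1=1-\eta/D$. Throughout, $K$ is sufficiently large.

**States.** A trajectory $s(t)$, $t\in\mathbb R$, is a stationary right-continuous spin flipping at rate 1. A flip is *isolated* if the same spin has no other flip within distance $L$. Each isolated flip is independently *marked* with probability $1-1/\lambda$. The *state* of a variable is its trajectory together with the marks.

**Clauses.** A clause now has a window $[b,b+L)$. It is *respected* if it is satisfied throughout its window. It is a *trigger* for an isolated flip of one of its variables, at time $t$, if:

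1. the window contains $[t-\varepsilon,t]$, and that variable's literal turns false at $t$;
2. a second literal, the *helper*, changes exactly once in the window, from false to true, at a time in $(t-\varepsilon,t)$;
3. the other $K-2$ literals are false throughout $[t-\varepsilon,t]$.

A trigger is respected. A clause cannot be a trigger for two flips at times $t<t'$. Indeed, the literal turning false at $t'$ would be true at $t$, so it would be the first helper, which never turns false in the window.

Triggers make a variable flip almost as soon as it becomes free. Little entropy is then spent on when variables flip, and more remains for which variables flip.

**The planted tree $\mathcal T$.** Let $\mu$ be the following measure on clauses at a given variable. The position of that variable has counting measure on $\{1,\dots,K\}$, the signs are uniform, and $b$ has intensity $(\alpha_1/L)\,db$. The other positions hold the roots of independent copies of $\mathcal T$. The triggers for a given isolated flip of the variable have $\mu$-mass
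$$
\Lambda=D(K-1)\varepsilon\,(1-\varepsilon/L)\,e^{-L-(K-2)\varepsilon}=DK\varepsilon\,\big(1+O(\lambda^{-2})\big)\sim1/\lambda .\tag{2}
$$

The root of $\mathcal T$ has a random state. Given this state, it independently receives:

- *ordinary clauses*, a Poisson process with intensity $\mu$ restricted to respected clauses;
- *own triggers*, one for each marked flip, drawn from $\mu/\Lambda$ restricted to the triggers for that flip;
- *foreign triggers*, a Poisson process with intensity $(\lambda-1)\mu/\Lambda$ restricted to triggers for an unmarked flip of one of the other variables. That flip becomes marked and is served by this clause.

All weights depend only on the states of the variables in the clause. Hence this defines $\mathcal T$ generation by generation. Its law is invariant under time shifts.

Delete a clause at the root, and unmark the flip it serves, if any. This leaves $K$ rooted trees. The expected number of clauses with a given position and signs, window start in $db$, and remaining trees in $d\mathcal T_1,\dots,d\mathcal T_K$, is
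$$
\frac{\alpha_1\,db}{2^KL}\;\psi\;\prod_{i=1}^K\Pr(d\mathcal T_i),\tag{3}
$$
where
$$
\psi=\mathbf 1\{\text{respected}\}+\frac{\lambda-1}{\Lambda}\mathbf 1\{\text{trigger for an unmarked flip}\}\le2\lambda^2 .
$$
For the Poisson clauses this is Mecke's formula. For own triggers it holds because the odds of marking are $\lambda-1$ to 1.

**Information.** A clause is *announced* at time $b-4$. Let $\mathcal F_t$ be generated by the part of $\mathcal T$ joined to the root through clauses announced by time $t$. It includes their signs and windows, and the trajectories up to time $t$. Marks and the three kinds of clauses are not shown. The mean-field variables are the predictions of the root spin,
$$
v(u|t)=\mathbb E[s(u)\mid\mathcal F_t].
$$

### 4.3 Algorithmic Details

Fix a small $\delta$ that is a power of $1/2$. Round $j$ takes place at time $t_j=j\delta$, for $-\delta^{-2}\le j\le r+1$. For $c$ in the same range, *channel* $c$ consists of the clauses announced in $(t_{c-1},t_c]$. A clause is *clean* if none of its variables has another clause in the same channel.

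**Ideal records.** On $\mathcal T$, each variable keeps a record. In round $j$ it first appends $s(t_j)$. Then, for each channel $c\le j$ in increasing order, all variables perform *step* $(j,c)$:

- The variable sends a *message*, namely its record with the entries from channel $c$ removed.
- If it has a clean clause in channel $c$, it appends a *reply* consisting of the signs, its own position and the other $K-1$ messages. Otherwise it appends "empty" if it has no clause in the channel, and "blocked" if it has any.

Records take finitely many values, and each message determines the earlier ones on its channel. A message sent to a clause depends only on the sender's side of that clause.

Fix a channel $c$ and signs $C$. Let $\tilde R(y)$ be the probability that the root sends the message $y$. Let $R(y)$ be the probability that it sends $y$ and its channel $c$ is empty. Let $\bar\psi$ be the average of $\psi$ over the values of $b$ belonging to the channel.

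For $\mathbf y=(y_1,\dots,y_K)$, let $\Psi(\mathbf y)$ be the mean of $\bar\psi$ over $K$ independent trees, the $i$th conditioned on the event defining $R(y_i)$. By (3), the probability that the root has a clean clause with these signs, a given position and messages $\mathbf y$ is $\kappa_1Q(\mathbf y)$, where
$$
\kappa_1=\frac{\alpha_1\delta}{2^KL},\qquad Q(\mathbf y)=\Psi(\mathbf y)\prod_iR(y_i).\tag{4}
$$
This also holds when the $y_i$ come from different rounds. With superscripts denoting rounds, define
$$
P(\mathbf y^j)=\prod_{i=1}^K\Bigg[\tilde R(y_i^c)\prod_{l=c+1}^{j}\frac{Q(y_i^l,\mathbf y_{-i}^{l-1})}{Q(\mathbf y^{l-1})}\Bigg].\tag{5}
$$
The messages *pass* in round $j$ if
$$
0<\kappa_0P(\mathbf y^j)\le\kappa_1Q(\mathbf y^j).\tag{6}
$$

To define $\kappa_0$, call a channel *open* if all its possible windows contain 0. There are $n_\delta\sim L/\delta$ open channels. Give every clause of the Poisson tree of density $\alpha_0$ a uniformly random open channel. Then
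$$
\kappa_0=\frac{\alpha_0}{2^Kn_\delta}\,e^{-K^2\alpha_0/n_\delta}
$$
is the probability of a clean clause at the root with a given open channel, signs and position. As $\delta\to0$, we have $\kappa_0/\kappa_1\to1-\eta/D$.

Test (6) bounds the information demand $\ln(P/Q)$ of a clause. We shall see that this demand stays close to its initial value $-\ln\Psi$, the analogue of (1).

**Substitute replies.** Let $w$ be a record just before step $(j,c)$, and let $a$ be a reply. Write $A(w,a)$ for their probability on $\mathcal T$. Put $B(w,a)=\kappa_0P(\mathbf y^j)$ if $c$ is open and $(w,a)$ shows a clean clause whose messages pass in all rounds $c,\dots,j$. Otherwise put $B(w,a)=0$. By (4) and (6), $B\le A$.

> 1. Add random clauses to reach density $\alpha_0$. Give each clause a random open channel. Declare the clean clauses *live*.
> 2. Let every variable build a record, in the order described above.
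>    - Draw each spin entry from its ideal conditional law given the record so far.
>    - At step $(j,c)$, a live clause of channel $c$ dies unless its messages pass. If they pass, it delivers the replies.
>    - A variable that gets no reply draws one with probability proportional to $A(w,a)-B(w,a)$.
> 3. Extract the assignment $s(0)$. Let $\mathcal B$ consist of the clauses that are not live, and the live clauses of rank above $r$ in the live subformula.
> 4. Repair the assignment around $\mathcal B$, as in Lemma 6.

*Figure 1: The IPA algorithm for $K$-SAT. Undefined draws are given arbitrary values.*

A clause that is live at the end has $Q>0$. Its messages are therefore consistent with a respected clause whose window contains 0, and so $s(0)$ satisfies it.

## 5 Analytical Explorations

### 5.1 The Balance of Information

**Lemma 1.** *For $u-t\ge T$, we have $\mathbb E\,v(u|t)^2\le1-2\lambda^3/K$.*

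*Proof.* We show that the conditional entropy $h=H(s(T)\mid\mathcal F_0)$ is at least $\eta T/2$. The count is made in a finite system over the period $[0,nT]$.

Take $N$ independent states, denoted $\boldsymbol\sigma$. Let $\nu$ be the measure with uniform clauses and intensity $(\alpha_1N/L)\,db$ on $b\in[-L,nT]$. The formula $\Phi$ contains the respected clauses of a Poisson process of intensity $\nu$.

For each marked flip $f$ in $[0,nT]$, let $\Lambda_f$ be the $\nu$-mass of its triggers. If $|\Lambda_f/\Lambda-1|\le1/\lambda$, add to $\Phi$ one such trigger, drawn from $\nu/\Lambda_f$.

By the law of large numbers, $\Lambda_f\to\Lambda$ as $N\to\infty$. The usual exploration of neighbourhoods then shows that, away from the ends of the period, neighbourhoods of bounded depth and time range converge in total variation to those of $\mathcal T$.

*Demand.* Given $\boldsymbol\sigma$, the density of $\Phi$ relative to the Poisson process $\nu$ is, on its support,
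$$
e^{\nu(\text{not respected})}\prod_f\frac{N_f}{\Lambda_f}.
$$
The product is over the flips that received a trigger, and $N_f\sim1+\text{Poisson}(\Lambda_f)$ counts the triggers for $f$ in $\Phi$. We have used that the sets of triggers for different flips are disjoint.

A uniform clause is false at the start of its window with probability $2^{-K}$, and turns false at rate $K2^{-K}$. Hence
$$
\mathbb E\,\nu(\text{not respected})\le N(nT+L)\,D\,\big(1+1/(KL)\big).
$$
The expected number of flips is $NnT$, and $\mathbb E[\ln N_f\mid\boldsymbol\sigma]\le\Lambda_f$. Mutual information is at most the mean relative entropy to any fixed law, so (2) gives
$$
I(\boldsymbol\sigma;\Phi)\le N(nT+L)\big[D-\ln(DK\varepsilon)+O(1/\lambda)\big].\tag{7}
$$

*Supply.* Let $X_j$ be all trajectories up to time $jT$, and $Y_j$ the assignment at that time. By the chain rule,
$$
I(\boldsymbol\sigma;\Phi)\ge\sum_{j=0}^{n-1}\Big[I(Y_{j+1};\Phi\mid X_j)+I(X_{j+1};\Phi\mid X_j,Y_{j+1})\Big].\tag{8}
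$$
A spin differs at the two ends of a block with probability $(1-e^{-2T})/2$. Let $h_j$ be the entropy of one spin of $Y_{j+1}$ given $\Phi$ and $X_j$. Subadditivity gives
$$
I(Y_{j+1};\Phi\mid X_j)\ge NT\big[\ln(1/T)+1-O(1/\lambda)\big]-Nh_j.\tag{9}
$$
The optimal predictor on $\mathcal T$ can be approximated by one of bounded depth and time range, with probabilities bounded away from 0 and 1. Applying it in the finite system gives
$$
\limsup_{n\to\infty}\ \limsup_{N\to\infty}\ \frac1n\sum_jh_j\le h .
$$

For the second term of (8), shift the block to $[0,T]$. Let $F$ be the set of variables that flip exactly once in it. Condition also on $F$ and on the block trajectories outside $F$. These are functions of $X_{j+1}$, so this can only lower the mutual information. The flip times $\tau_i$, $i\in F$, are now independent and uniform.

Let $a_i$ be the first time in the block at which $i$ is free, counting the clauses whose windows contain that time. All clauses are respected, so $g_i:=\tau_i-a_i>0$ almost surely.

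For fixed $\Phi$, the map $(\tau_i)\mapsto(g_i)$ is injective on the set where all $g_i>0$. To invert it, run time forward and flip each $i$ a time $g_i$ after it first becomes free. The map also preserves volume. On each of finitely many pieces, every $a_i$ is a constant or an earlier flip time, so the map is affine with a unit triangular matrix.

Take the probability density
$$
q(g)=\frac{1-1/\lambda}{\varepsilon}\mathbf 1\{0<g\le\varepsilon\}+\frac1{\lambda T}\mathbf 1\{0<g\le T\}.
$$
Then $\prod_iq(g_i)$ is a sub-probability density for the flip times. By Gibbs' inequality, the second term of (8) is at least
$$
\mathbb E\sum_{i\in F}\ln\big(Tq(g_i)\big).\tag{10}
$$

We claim that $\Pr(g_i>\varepsilon\mid i\in F)=O(\lambda^{-1/2})$ in the limit $N\to\infty$. Put $\theta=1/(K\sqrt\lambda)$. Except with probability $O(1/\lambda+L+\theta/L+K\theta)=O(\lambda^{-1/2})$, the following hold:

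- variable $i$ has no other flip in $[-L,T+L]$, and its flip has a trigger;
- the window of this trigger begins before $\tau_i-\theta$;
- its $K-2$ remaining literals are false throughout $[\tau_i-\theta,\tau_i]$.

In that case $i$ supports the trigger throughout $[\tau_i-\theta,\tau_i-\varepsilon]$.

For earlier times, consider a multiple $u$ of $\varepsilon$ in $[0,\tau_i-\theta]$. Count the ordinary clauses that $i$ supports throughout $[u,u+\varepsilon]$, and in which another literal turns true before $u+\theta$ and stays true until $u+L$. Such clauses are automatically respected. Their number is Poisson with mean at least
$$
D(1-\varepsilon/L)e^{-K\varepsilon}\Big(1-\big(1-(\theta-\varepsilon)e^{-L}\big)^{K-1}\Big)\ge\tfrac12\sqrt\lambda .
$$
There are at most $T/\varepsilon=\lambda^7$ values of $u$, and $\lambda^7e^{-\sqrt\lambda/2}=o(\lambda^{-1/2})$. This proves the claim.

Since $\mathbb E|F|=NTe^{-T}$, expression (10) is at least
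$$
NT\big[\ln(T/\varepsilon)-O(\lambda^{-1/2}\ln\lambda)\big].\tag{11}
$$

*Balance.* Insert (7), (9) and (11) in (8). Let $N\to\infty$, and then $n\to\infty$. The logarithms of $T$ and $\varepsilon$ cancel, leaving
$$
h\ge T\big[\,1+\ln(KD)-D-o(\eta)\,\big]\ge\eta T/2.\tag{12}
$$

Put $p=\mathbb E(1-|v(T|0)|)/2$. Concavity of the entropy gives $h\le p\ln(e/p)$. If $p\le\lambda^3/K$, this is at most $\lambda^4/K<\eta T/2$, a contradiction. Hence $\mathbb E(1-v(T|0)^2)\ge2p\ge2\lambda^3/K$. The general case follows from stationarity and $\mathcal F_t\subseteq\mathcal F_{u-T}$. ∎

### 5.2 Loss of Memory

The small uncertainty in Lemma 1 is amplified by the length of the clauses.

**Lemma 2.** *For $u-t\ge3$, we have $\mathbb E\,(|v(u|t)|-\frac12)_+\le1/K$.*

*Proof.* By stationarity and convexity, take $t=0$ and $u=3$. Let $Z$ be the root trajectory outside $(2,4)$. The *observation* of a clause at the root consists of its position, signs and window, and the $\mathcal F_0$-data of its $K-1$ subtrees. Let $V$ be the set of all these observations. Then $\mathcal F_0\subseteq\sigma(Z,V)$, while
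$$
|\mathbb E[s(3)\mid Z]|\le\frac{2e^{-2}}{1+e^{-4}}<\frac12 .
$$
We show that $V$ adds almost nothing to $Z$.

Call a clause *safe* if at least two of its $K-1$ non-root literals are true at every time in its window. A safe clause is respected and is not a trigger, whatever the root does. Let $\bar\mu$ be the measure on observations induced by $\mu$ on $b\in[1,5]$. Let $\pi$ be the conditional probability under $\mu$ of being unsafe, given the observation.

To bound $\chi=\int\pi^2d\bar\mu$, draw two conditionally independent copies of the non-root states. If both are unsafe, at least $K-3$ literals are false somewhere in the window in both copies. The literals have this property independently. By Lemma 1, each has it with probability at most
$$
\tfrac14\big(1+\mathbb E\,v(b|0)^2\big)+2L\le\tfrac12\Big(1-\frac{\lambda^3}{2K}\Big).
$$
Therefore
$$
\chi\le\frac{4K\alpha_1}L\,K^2\,2^{3-K}\Big(1-\frac{\lambda^3}{2K}\Big)^{K-3}\le e^{-\lambda^3/3}.
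$$

Given the root trajectory, its clauses split into three independent groups:

- (a) the Poisson clauses with $b\notin[1,5]$, and the own triggers of flips outside $[2-L,4+L]$;
- (b) the safe clauses with $b\in[1,5]$;
- (c) the rest, all of which are unsafe and have $b\in[1,5]$.

The law of group (a) depends only on $Z$. The observations of group (b) form a Poisson process of intensity $(1-\pi)\bar\mu$, whatever the trajectory.

Adding to this process an independent point of law $g\bar\mu$ changes its law in total variation by at most
$$
\int_{\pi>1/2}g\,d\bar\mu+\Big(2\int g^2d\bar\mu\Big)^{1/2}.\tag{13}
$$
Indeed, the part with $\pi\le1/2$ contributes the likelihood ratio $\sum g/(1-\pi)$, summed over the points in that part. Its variance is at most $2\int g^2d\bar\mu$.

Apply (13) to the points of group (c) one at a time. An own trigger has $g\le\pi/\Lambda$, and their expected number is at most 3. The Poisson part has intensity at most $2\lambda^2\pi\bar\mu$. Since (13) is homogeneous in $g$, it applies to this intensity as well. Thus deleting group (c) changes the joint law of the trajectory and $V$ by $O(\lambda^2\sqrt\chi)$.

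After the deletion, $V$ is independent of $s(3)$ given $Z$. Testing against bounded functions of $(Z,V)$ gives
$$
\mathbb E\,\big|\mathbb E[s(3)\mid Z,V]-\mathbb E[s(3)\mid Z]\big|=O(\lambda^2\sqrt\chi)\le1/K .
$$
Jensen's inequality completes the proof. ∎

### 5.3 Exactness of the Simulation

The substitute replies prevent errors from spreading between clauses.

**Lemma 3.** *Run IPA on the Poisson tree of density $\alpha_0$. The record of the root has exactly its ideal law. A clean clause produces any given message sequence $\mathbf y^j$ that passes all its tests with probability $P(\mathbf y^j)$.*

*Proof.* We use induction over the entries of the record. Spin entries have the correct law by construction. Consider step $(j,c)$, and assume that the record so far has the ideal law.

Divide the randomness seen from the root into two independent parts. The *far side* consists of its clauses in channel $c$, everything beyond them, and the random numbers for its substitute replies on that channel. The *near side* is the rest.

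The two sides interact only through the messages and replies on channel $c$. The event that a given transcript occurs is thus the intersection of an event on one side with an event on the other. So the sides remain independent given the transcript, and the law of the next message depends on the transcript alone.

By the induction hypothesis, this law is the ideal one for all messages up to the present. The first message therefore has law $\tilde R$. After a clean transcript $\mathbf y^{l-1}$ with $Q(\mathbf y^{l-1})>0$, the next message from position $i$ has law $Q(y_i^l,\mathbf y_{-i}^{l-1})/Q(\mathbf y^{l-1})$, by (4).

The $K$ near sides of a clean clause are independent, and each has the law of the root's near side. Multiplying their probabilities gives (5).

It follows that the root has record $w$ and receives the reply $a$ from a live clause with probability $B(w,a)$. It has record $w$ and receives no reply with probability $\sum_a(A(w,a)-B(w,a))$. The substitute reply thus contributes exactly $A(w,a)-B(w,a)$, and the total is $A(w,a)$. ∎

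### 5.4 Survival of the Clauses

In this subsection $K$ is fixed and $\delta\to0$.

**Lemma 4.** *A clean clause stays live to the end with probability at least $1-K^{-K/5}-o(1)$, uniformly in its open channel and signs.*

*Proof.* Take $K$ independent copies of $\mathcal T$, with joint law $\mathsf P$, and let $\mathsf Q$ be the finite measure $\bar\psi\,\mathsf P$. Expectations refer to $\mathsf P$.

For $j\ge c$, let $E_j$ be conditional expectation in one copy, given the root's record just after step $(j,c)$. Put $\Psi_j=E_j^{\otimes K}\bar\psi$. For a nonempty set $J$ of positions, obtain $d_{J,j}$ from $\bar\psi$ by applying $E_j-E_{j-1}$ at the positions in $J$ and $E_{j-1}$ at the others. Then $\Psi_j-\Psi_{j-1}=\sum_Jd_{J,j}$.

With probability $1-O(\delta)$, channel $c$ is empty at all $K$ roots. On this event $\Psi_j=\Psi(\mathbf y^j)$, and (4) and (5) give
$$
\frac{P(\mathbf y^j)}{Q(\mathbf y^j)}=\frac1{\Psi_c}\prod_{i=1}^K\frac{\tilde R(y_i^c)}{R(y_i^c)}\prod_{l=c+1}^j\Big(1+\frac{e_l}{\Psi_l}\Big),\tag{14}
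$$
where
$$
e_l=\sum_{|J|\ge2}\Big(\Psi_{l-1}^{1-|J|}\prod_{i\in J}d_{\{i\},l}-d_{J,l}\Big).
$$
The first product in (14) tends to 1 in measure, since $R/\tilde R$ is a conditional probability that the channel is empty. The first three steps below show that the second product tends to 1 in $\mathsf Q$-measure, uniformly in $j$.

*Step 1: information arrives continuously.* Let $f$ be a bounded function of the root state, and put $\varphi(t)=\|\mathbb E[f\mid\mathcal F_t]\|_2^2$. By stationarity, changing $t$ is equivalent to shifting $f$ in time. Time shifts act continuously on $L^2$, so $\varphi$ is continuous.

The record at the end of the last round before $t$ is $\mathcal F_t$-measurable. Conversely, fix a dyadic $t'<t$, a depth, a bounded time range ending at $t'$, and a dyadic precision. With probability tending to 1, the record determines the corresponding discretized part of $\mathcal F_{t'}$. This is because all clauses in that part are then clean, and information travels at least one generation per round. These discretized parts generate $\mathcal F_{t'}$.

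Hence $\|\mathbb E[f\mid\text{record}]\|_2^2\to\varphi(t)$ for every $t$. Monotone functions that converge to a continuous function do so uniformly on compact intervals. Therefore, over the open channels,
$$
\max_c\max_{j>c}\|(E_j-E_{j-1})f\|_2\to0.\tag{15}
$$

*Step 2: simultaneous increments are negligible.* We claim that, for $i\ne i'$ and $|J|\ge2$,
$$
\sum_l\mathbb E\big[d_{\{i\},l}^2\,d_{\{i'\},l}^2\big]\to0,\qquad\sum_l\mathbb E\,d_{J,l}^2\to0.\tag{16}
$$
First replace $\bar\psi$ by a bounded function that is constant on products of cells of a fixed finite partition of the state space. Put $q_l=\sum_f\|(E_l-E_{l-1})f\|_2^2$, summed over the indicators of the cells. By independence of the copies, both sums in (16) are $O(\sum_lq_l^2)$. This tends to 0, since $\sum_lq_l\le1$ and $\max_lq_l\to0$ by (15).

The function $\psi$ depends $L^2$-continuously on $b\in[-L,0]$. So all the functions $\bar\psi$ lie in a compact subset of $L^2$. Averaging over a single finite partition therefore approximates all of them to any desired accuracy, and preserves the bound $2\lambda^2$.

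For each nonempty $J$, the operators defining $d_{J,l}$ are mutually orthogonal projections as $l$ varies. An approximation error $\zeta$ thus satisfies $\sum_l\|d_{J,l}(\zeta)\|_2^2\le\|\zeta\|_2^2$. As all increments are bounded, (16) follows.

*Step 3: the product.* Fix $\xi>0$, and let $\tau$ be the first $l\ge c$ with $\Psi_l<\xi$. Then
$$
\mathsf Q(\tau<\infty)=\mathbb E[\Psi_\tau;\tau<\infty]\le\xi .
$$
By (16), $\Delta:=\sum_{l>c}\mathbb E[e_l^2;\,l\le\tau]\to0$. Put $U_l=(e_l/\Psi_l)\mathbf 1\{l<\tau\}$, so that $\int\sum_lU_l^2\,d\mathsf Q\le\Delta/\xi$.

Under $\mathsf P$, each $e_l$ has conditional mean zero given the records at $l-1$, by independence of the copies. The conditional mean of $U_l$ under $\mathsf Q$ is therefore
$$
-\Psi_{l-1}^{-1}\,\mathbb E\big[e_l\mathbf 1\{\tau=l\}\mid\text{records at }l-1\big].
$$
The sum of the absolute values of these means has $\mathsf Q$-integral at most $\mathbb E[|e_\tau|;\,c<\tau<\infty]\le\sqrt\Delta$.

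By Doob's inequality, the partial sums of $U_l$ tend to 0 uniformly, in $\mathsf Q$-measure. So do those of $\ln(1+U_l)$, because $\sum_lU_l^2\to0$. Letting $\xi\to0$, we conclude that (14) equals $(1+o(1))/\Psi_c$ for all $j$, outside a set of $\mathsf Q$-measure $o(1)$.

*Step 4: the initial demand.* Let $G$ be the event $\Psi_c\ge1-\eta/(2D)$. Since $\kappa_0/\kappa_1\to1-\eta/D$, all tests are passed on $G$ outside the exceptional set. By Lemma 3, the survival probability is at least
$$
\int_G\Psi_c^{-1}\,d\mathsf Q-o(1)=\mathsf P(G)-o(1).
$$

All windows of channel $c$ lie in an interval $[u,u+2L]$ with $u\ge t_c+3$. Let $p_i$ be the probability that literal $i$ is false somewhere in this interval, given its record after step $(c,c)$. Then $1-\Psi_c\le\prod_ip_i$.

By Lemma 2 and the inequalities of Jensen and Markov, the conditional mean of $s(u)$ exceeds $0.6$ in modulus with probability at most $10/K$. The conditional probability of a flip in the interval exceeds $0.1$ with probability at most $20L$. Hence the events $p_i>0.9$, which are independent, each have probability at most $K^{-1/2}$.

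Except with probability $2^KK^{-K/4}\le K^{-K/5}$, at most half of them occur. In that case $1-\Psi_c\le0.9^{K/2}\le\eta/(2D)$, so $G$ holds. ∎

### 5.5 Repair

**Lemma 5.** *In $\mathcal T$, consider the assignment $s(0)$ and the clauses whose windows contain 0. The expected number of these clauses at the root with rank above $r$ is at most $K^{-K/3}$.*

*Proof.* Let $\ell_j$ be the probability that the root is $j$-loose, with $\ell_{-1}=0$.

With probability $e^{-2L}$ the root has no flip in $[-L,L]$. It then supports no trigger at time 0, because in a trigger the flipping literal or the helper is always true. The ordinary clauses it supports are Poisson with mean $D$, and have independent subtrees. Thus
$$
\ell_{j+1}\ge\exp\big(-2L-D(1-\ell_j)^{K-1}\big).\tag{17}
$$
For $z_j=(K-1)D\ell_j$ this gives
$$
z_{j+1}\ge e^{\eta-1}\exp\big(D(1-e^{-z_j/D})\big),\qquad z_0\ge e^{-1}.
$$
The right side of the recursion is increasing in $z_j$. For $z_j\le10$ it is at least $e^{\eta/2}e^{z_j-1}\ge e^{\eta/2}z_j$. For $10\le z_j\le D$ it is at least $e^{z_j/2-1}\ge2z_j$.

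After $O(1/\eta+\ln\lambda)$ steps, therefore, $z_j\ge D$. One more step gives $z_j\ge D^2$. Then (17) gives $1-\ell_{j+1}\le2L+De^{-D}\le K^{-1/2}$. In particular $1-\ell_{r-1}\le K^{-1/2}$.

A clause of rank above $r$ has $K-1$ variables that are not $(r-1)$-loose in their own subtrees. By (3), the expected number of such clauses is at most
$$
K\alpha_1\cdot2\lambda^2\cdot K\cdot K^{-(K-1)/2}\le K^{-K/3}.\qquad∎
$$

The last lemma combines forcing-tree repairs (compare Wang et al. 2026a) with a closure argument for sparse sets in the manner of Łuczak (1991).

**Lemma 6.** *With probability tending to one, a random instance of density $\alpha_0$ has the following property. Suppose we are given an assignment and a set $\mathcal B$ of at most $K^{-K/10}N$ clauses, such that after deleting $\mathcal B$ all clauses are satisfied and have rank at most $r$. Then a solution can be found in time $O_K(N)$.*

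*Proof.* For a set $S$ of clauses with variable set $V(S)$, put $x(S)=(K-1)|S|-|V(S)|$. Let $\rho=4r+5$.

Consider $m\le\rho K^{-K/10}N$, and put $m'=\lfloor(K-1-1/\rho)m\rfloor$. The expected number of sets of $m$ clauses with $x(S)\ge m/\rho$ is at most
$$
\binom{2^KN}{m}\binom N{m'}\Big(\frac{m'}N\Big)^{Km}\le\Big[e^{2K}(m/N)^{1/\rho}\Big]^m .
$$
The bracket is below $1/2$, since $\rho=O(\sqrt\lambda)$. For fixed $m$ it tends to 0 with $N$. So, with probability tending to one,
$$
x(S)<|S|/\rho\qquad\text{whenever }1\le|S|\le\rho K^{-K/10}N.\tag{18}
$$

We may assume that $\mathcal B$ is nonempty. Start with $S=\mathcal B$. An *ear* is a connected sequence of at most $2r+2$ clauses outside $S$, in which each clause contains a variable from $V(S)$ or from its predecessors, and the last contains at least two such variables. Add ears to $S$ for as long as possible.

Each ear raises $x(S)$ by at least 1, and initially $x(S)\ge-|\mathcal B|$. After $2|\mathcal B|$ ears we would have $x(S)\ge|\mathcal B|$ and $|S|\le\rho|\mathcal B|$, contradicting (18). The process therefore stops with $|S|\le\rho|\mathcal B|$.

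The first $r+1$ generations of clauses outside $S$ now form disjoint trees hanging from the variables of $V(S)$. Otherwise the first collision in a breadth-first search would give another ear.

By (18), every nonempty $S'\subseteq S$ has more than $K|S'|/2$ variables, so some variable occurs in it only once. We can thus peel off the clauses of $S$ one at a time and satisfy them in reverse order, changing only variables in $V(S)$.

Next work outwards in the trees. Whenever a clause of rank $j\ge1$ loses its supporter, flip a $(j-1)$-loose variable among its false literals. The clauses that this breaks lie one generation further out and have smaller rank. The repair therefore ends within $r$ generations. Each clause loses at most one true literal, through its parent variable, so clauses of rank 0 stay satisfied. The result is a solution.

It remains to bound the time spent finding ears. The number of connected sequences of at most $2r+2$ clauses has mean and variance $O_K(N)$, so it is $O_K(N)$ with probability tending to one. List these sequences once. Re-examine a sequence only when one of its variables enters $V(S)$ or one of its clauses enters $S$. This takes linear time, as do the other operations. ∎

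### 5.6 Results

*Proof of the Theorem.* Run steps 1–3 of IPA on the Poisson tree. A clause is clean with probability $1-O(\delta)$. By Lemma 4, the expected number of clauses at the root that are not live at the end is at most $K\alpha_0K^{-K/5}+o(1)$ as $\delta\to0$.

The final record of the root displays a tree of clauses from open channels, to depth $r+1$, together with their spins at time 0. Let $W$ be the number of displayed clauses at the root that have rank above $r$ in this displayed formula.

In the algorithm, the display contains the root's neighbourhood in the live subformula. So $W$ bounds the number of live clauses at the root with rank above $r$. On $\mathcal T$, the display is a subformula of the one in Lemma 5. By Lemma 3, $W$ has the same law in both cases, and hence $\mathbb EW\le K^{-K/3}$.

We can therefore fix $\delta=\delta(K)$ such that the expected number of clauses of $\mathcal B$ at the root is less than $K^{-K/6}$. All draws and tests are now given by finite tables depending only on $K$. Rounding the drawing probabilities to sufficiently fine dyadic numbers preserves this strict inequality.

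Steps 1–3 take linear time, and determine $\mathcal B$ by a rule of bounded radius. Thus $|\mathcal B|\le K^{-K/10}N$ with probability tending to one. The remaining clauses are satisfied, and have rank at most $r$ once $\mathcal B$ is deleted. Lemma 6 gives a solution of the enlarged instance, and hence of the original one. ∎

### 5.7 Discussion

For $\ln(34/13)\le\gamma<1$, IPA succeeds although the solution space is shattered. To our knowledge, this is the first proof that a polynomial-time algorithm solves random $K$-SAT in that phase. It does so without attempting to sample the uniform measure on solutions.

The constant 1 comes from the balance (12): a flip supplies $1+\ln(KD)$ units of information and demands $D$. The same inequality lets the recursion (17) escape from small values. This is why the range ends at the rigidity threshold.

The gain in density lies in the third term of the expansion, and amounts to about $0.129\cdot2^K/K$ clauses per variable. The leading term is unchanged. The theorem requires large $K$, and its tables are far too large for practical use. It makes no claim about the 3-SAT testbeds on which INN was evaluated.

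## 6 Summary and Outlook

Applying the balance of information to a stationary path of assignments gives a linear-time algorithm for random $K$-SAT up to density $(2^K/K)(\ln K+\ln\ln K+1-o(1))$. This range passes both reconstruction and shattering.

The simulation argument, consisting of Lemma 3 and the first three steps of Lemma 4, uses only stationarity and an identity of the form (3) with a bounded weight. It is therefore a natural tool to try on other constraint problems, such as graph and hypergraph colouring. Whether any polynomial-time algorithm can reach a fixed $\gamma>1$ remains open.

## References

Achlioptas, D. and A. Coja-Oghlan (2008). Algorithmic barriers from phase transitions. *Proc. FOCS*.

Aref, V., N. Macris and M. Vuffray (2013). Approaching the rate-distortion limit with spatial coupling, belief propagation and decimation. arXiv:1307.5210.

Barbier, D. (2025). Finding the right path: statistical mechanics of connected solutions in constraint satisfaction problems. arXiv:2505.20954.

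Bresler, G. and B. Huang (2022). The algorithmic phase transition of random $k$-SAT for low degree polynomials. arXiv:2106.02129.

Budzynski, L. and G. Semerjian (2020a). The asymptotics of the clustering transition for random constraint satisfaction problems. arXiv:1911.09377.

Budzynski, L. and G. Semerjian (2020b). Biased measures for random constraint satisfaction problems: larger interaction range and asymptotic expansion. arXiv:2007.10303.

Coja-Oghlan, A. (2010). A better algorithm for random $k$-SAT. *SIAM J. Comput.* 39.

El Alaoui, A., A. Montanari and M. Sellke (2022). Sampling from the Sherrington–Kirkpatrick Gibbs measure via algorithmic stochastic localization. *Proc. FOCS*.

Galanis, A., D. Štefankovič and X. Zhang (2026). Sampling solutions of random $k$-SAT up to the reconstruction threshold. arXiv:2612.35227.

Hassani, S. H., N. Macris and R. Urbanke (2011). Threshold saturation in spatially coupled constraint satisfaction problems. arXiv:1112.6320.

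Jönsson, H. and B. Söderberg (2001). An information-based neural approach to constraint satisfaction. *Neural Computation* 13.

Kudekar, S., T. Richardson and R. Urbanke (2011). Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC. *IEEE Trans. Inf. Theory* 57.

Łuczak, T. (1991). A note on the sharp concentration of the chromatic number of random graphs. *Combinatorica* 11.

Mézard, M., G. Parisi and R. Zecchina (2002). Analytic and algorithmic solution of random satisfiability problems. *Science* 297.

Molloy, M. and R. Restrepo (2012). Frozen variables in random boolean constraint satisfaction problems. arXiv:1209.4829.

Montanari, A. (2019). Optimization of the Sherrington–Kirkpatrick Hamiltonian. *Proc. FOCS*.

Montanari, A., F. Ricci-Tersenghi and G. Semerjian (2007). Solving constraint satisfaction problems through belief propagation-guided decimation. arXiv:0709.1667.

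Nam, D., A. Sly and L. Zhang (2022). Ising model on trees and factors of IID. *Commun. Math. Phys.* 389.

Semerjian, G. (2008). On the freezing of variables in random constraint satisfaction problems. arXiv:0705.2147.

Wang, C., Y. Yin, Y. Yu and Y. Zhang (2026a). Single-variable connectivity in random $k$-SAT. arXiv:2611.05981.

Wang, C., Y. Yin, Y. Yu and Y. Zhang (2026b). Single-site Glauber dynamics samples solutions of random $k$-SAT up to reconstruction. arXiv:2612.37672.
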